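\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.3em,itemsep=0pt,topsep=2pt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\case}[1]{\medskip\noindent\textit{#1}}

\title{The burning number conjecture for large graphs:\\ rigidity of random covers, stability, and exact rounding}
\author{Claude}
\date{Autonomous unpublished manuscript}

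\begin{document}
\maketitle

\begin{abstract}
Wu and Lu [arXiv:2608.18967] proved that every finite metric tree of length $L\ge2r$ has a random ball cover whose expected radius measure is at most $(L/r)U[0,r]$. Their theorem is a fractional, continuous form of the Burning Number Conjecture, and they left the discrete problem open. We solve it for large graphs: every connected graph of sufficiently large order $n$ has burning number at most $\lceil\sqrt n\rceil$. The best previous general bound was $(1+o(1))\sqrt n$, due to Norin and Turcotte.

We first show that the coefficient $L/r$ can be lowered for every metric tree other than an interval or a star with all arms of length $r$. A stability version of this result and a linear programming argument burn every large tree that is not built mostly from one of these two shapes. We cover the two remaining families by exact constructions. The threshold on $n$ comes from a compactness argument and is not computed.
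\end{abstract}

\section{Introduction}

In graph burning, one vertex is ignited in each round, and the existing fires advance along one edge per round. The burning number $b(G)$ is the number of rounds needed to reach every vertex. Equivalently, it is the least $k$ for which balls of radii $0,1,\ldots,k-1$ cover $V(G)$.

Alon~\cite{Alon} studied this process on the hypercube. Bonato, Janssen, and Roshanbin~\cite{BJR} gave it its name, showed that $b(P_n)=\lceil\sqrt n\rceil$, and proposed that no connected graph is harder to burn than a path.

\begin{conjecture}[Burning Number Conjecture~\cite{BJR}]\label{conj:burning}
Every connected graph $G$ of order $n$ satisfies $b(G)\le\lceil\sqrt n\rceil$.
\end{conjecture}

The first general bound was $2\lceil\sqrt n\rceil-1$~\cite{BJR}. Bessy et al.~\cite{Bessy} lowered the leading constant to $\sqrt{12/7}$, Land and Lu~\cite{LandLu} to $\sqrt{3/2}$, and Bastide et al.~\cite{Bastide} to $\sqrt{4/3}$. Norin and Turcotte~\cite{NT} then proved $b(G)\le(1+o(1))\sqrt n$.

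The exact bound has been obtained only for special classes. These include spiders~\cite{BonatoLidbetter,Das}, caterpillars~\cite{Hiller,Liu}, large trees that stay within a bounded distance of a path~\cite{Cox}, and trees with few vertices of degree two~\cite{Murakami,Ning}. Recently Peca-Medlin~\cite{Peca} settled combs, and Eichhorn, Zhang, and Zhukova~\cite{Rakes} settled rakes.

The method of Norin and Turcotte uses random covers of a finite metric tree $T$ of length $|T|$. A tuple of radii is a \emph{cover} if balls with these radii can be placed so as to cover $T$. Let $\C(T,0)$ be the set of covers whose radii sum to at most $|T|$. For a probability measure $\nu$ on $\C(T,0)$, let $E_\nu(A)$ be the expected number of radii in the Borel set $A$. Let $U[0,r]$ be the uniform probability measure on $[0,r]$. Wu and Lu proved the following conjecture of Norin and Turcotte.

\begin{theorem}[Wu--Lu, Theorem~1.3~\cite{WL}]\label{thm:WL}
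If $r>0$ and $T$ is a finite metric tree of length $L\ge2r$, then some probability measure $\nu$ on $\C(T,0)$ satisfies $E_\nu\le(L/r)U[0,r]$.
\end{theorem}

For $L=k^2$ and $r=k$, this says that each unit interval of radii is used at most once \emph{on average}. Burning requires a single cover, with centers at vertices, in which each integer radius is used at most once. Our main theorem provides such a cover for all large $k$.

\begin{theorem}\label{thm:main}
There is an integer $n_0$ such that every connected graph $G$ of order $n\ge n_0$ satisfies $b(G)\le\lceil\sqrt n\rceil$.
\end{theorem}

Paths attain this bound for every $n$. The proof rests on a strengthening of Theorem~\ref{thm:WL} itself.

\begin{theorem}\label{thm:strict}
Let $r>0$ and let $T$ be a finite metric tree of length $L\ge2r$. There are $\alpha<L/r$ and a probability measure $\nu$ on $\C(T,0)$ with $E_\nu\le\alpha U[0,r]$ if and only if $T$ is neither an interval nor a star with all arms of length $r$.
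\end{theorem}

The proof of Theorem~\ref{thm:main} has three steps. First, we prove the dual form of Theorem~\ref{thm:strict} and make it stable. We cut a tree with $k^2$ vertices into pieces of length $\Theta(k)$. If the tree cannot be burned in $k$ rounds, then either almost all pieces are close to paths, or almost all are close to stars with arms of length $k$.

Second, we treat path-like trees. A ball of radius $r$ covers $2r+1$ vertices of a path. We remove parts of the tree at this rate or better, and gain in proportion to the branching removed. The gain pays for the last balls, whose radii we can no longer choose.

Third, we treat star-like trees, where the scarce resource is the number of balls. Each piece receives one large ball and one smaller ball for all but one of its arms. The difficulty is to put the very smallest radii to use, and we resolve it by a matching argument.

We use the two-ball lemma of Norin and Turcotte~\cite{NT} and the classical duality for balls in trees~\cite{FHO,MeirMoon,Tamir}. The use of balanced matrices in this setting, the concentration inequality, and the averaging over three pieces come from Wu and Lu~\cite{WL}. Repeated leaf deletion appears in~\cite{Bastide,NT,Omar}. Accounting by the capacity $2r+1$ and pairing large with small radii are familiar from special classes; see, for example,~\cite{Rakes}. The equality cases, their stability, and the two exact constructions are the new ingredients.

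Theorem~\ref{thm:main} leaves Conjecture~\ref{conj:burning} open for $n<n_0$. Lemma~\ref{lem:stability} is proved by compactness, and we give no numerical value for $n_0$.

Section~\ref{sec:prelim} collects the preliminaries. Section~\ref{sec:rigidity} proves Theorem~\ref{thm:strict} and the reduction to two families. Section~\ref{sec:exact} covers these families and proves Theorem~\ref{thm:main}. Section~\ref{sec:consequences} gives two consequences.

\section{Preliminaries and tree decompositions}\label{sec:prelim}
\subsection{Notation and cited results}

A \emph{metric tree} is the realization of a finite tree with positive edge lengths. A \emph{unit star} is a metric star with at least two arms, all of length one. A \emph{tree}, without qualification, is a finite combinatorial tree, and we realize it with edges of length one when needed. Thus $|X|$ is its number of edges, and $v(X)=|X|+1$ is its number of vertices. A \emph{decomposition} is a family of subtrees whose union is the whole tree and whose lengths add up to its length.

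When we cover a tree, centers are vertices, radii are integers, and only vertices must be covered. A tree is \emph{$k$-burnable} if it is covered by balls with distinct radii from $\{0,\ldots,k-1\}$. A tree of diameter $d$ lies in a ball of radius $\lceil d/2\rceil$. By the Helly property of subtrees, balls $B(x_i,r_i)$ in a tree have a common vertex whenever $d(x_i,x_l)\le r_i+r_l$ for all $i,l$.

For a finite positive Borel measure $\sigma$ on a metric tree, put $M_\sigma(s)=\max_v\sigma(B(v,s))$, where balls are closed.

\begin{lemma}[Tamir~\cite{Tamir}; Fulkerson--Hoffman--Oppenheim~\cite{FHO}]\label{lem:balanced}
Let balls $B_1,\ldots,B_m$ cover a tree $X$, and give them costs $p_1,\ldots,p_m\ge0$. The least cost of a subfamily covering $X$ equals the largest total mass of a measure $\sigma$ on $V(X)$ with $\sigma(B_i)\le p_i$ for all $i$.
\end{lemma}

Indeed, the vertex--ball incidence matrix is balanced, so the covering program has an integral optimum; see also~\cite[Lemma~2.18]{WL}.

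\begin{lemma}[Meir--Moon~\cite{MeirMoon}]\label{lem:MM}
In a tree, the least number of balls of radius $\rho$ in a cover equals the largest number of vertices at pairwise distances greater than $2\rho$.
\end{lemma}

\begin{lemma}[Norin--Turcotte, Lemma~3.3~\cite{NT}]\label{lem:NT}
Let a metric tree $P$ of length $L\ge l>0$ have a decomposition into two subtrees of length at most $l$. There is $0\le a\le\min\{l/2-L/4,L/12\}$ such that, with $A=L/4+a$ and $B=L/4-3a$, the pair $(B-x,A+x)$ covers $P$ for all $0\le x\le B$, and one ball of radius $A+B$ covers $P$.
\end{lemma}

The next result is needed only for Theorem~\ref{thm:strict} and Corollary~\ref{cor:range}.

\begin{theorem}[Wu--Lu, Theorem~4.7~\cite{WL}]\label{thm:duality}
Let $T$ be a metric tree, let $0<r\le|T|$, and let $\beta$ be a finite positive Borel measure on $[0,r]$. Some probability measure $\nu$ on $\C(T,0)$ satisfies $E_\nu\le\beta$ if and only if $\sigma(T)\le\int M_\sigma\,d\beta$ for every finite positive Borel measure $\sigma$ on $T$.
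\end{theorem}

\subsection{Limbs, tours, and clusters}

A \emph{limb} of a rooted tree consists of a vertex, some of its children, and all descendants of these children. The following two facts are standard.

\begin{lemma}\label{lem:limb}
Let $\Lambda\ge1$ be an integer and let $X$ be a rooted tree with $|X|\ge\Lambda$. Then $X$ has a limb of length between $\Lambda$ and $2\Lambda$, and a decomposition into subtrees of length between $\Lambda$ and $3\Lambda$.
\end{lemma}

\begin{proof}
Take a deepest vertex with at least $\Lambda$ descendants other than itself. Each child contributes at most $\Lambda$ edges, so we may add children until the length first reaches $\Lambda$. For the decomposition, remove such limbs repeatedly and join the remainder to the last one.
\end{proof}

\begin{lemma}\label{lem:tour}
Let distinct vertices $z_1,\ldots,z_j$ span a subtree $S$, and let $i\ne l$. They have a cyclic order in which $z_l$ follows $z_i$ and the distances between consecutive vertices sum to at most $2|S|$.
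\end{lemma}

\begin{proof}
Take a depth-first tour of $S$ that starts with the path from $z_i$ to $z_l$. The rest of the tour visits every vertex, and we list the other $z$'s in the order in which it meets them.
\end{proof}

From now on $K\ge1000$ is an integer, constants in $O(\cdot)$ depend only on $K$, and $k$ is large in terms of all other constants.

\begin{definition}
Let $\theta>0$ and $3\le j\le4K$. A tree $Q$ is a \emph{$\theta$-cluster with $j$ tips} if $|Q|\le(j+\theta)k$ and $Q$ has vertices $z_1,\ldots,z_j$ at pairwise distances at least $(2-\theta)k$.
\end{definition}

\begin{lemma}\label{lem:cluster}
Such a cluster has a vertex $c$ with the following properties. The paths from $c$ to the tips have length $k+O(\theta k)$, any two of them share $O(\theta k)$ edges, and together they contain all but $O(\theta k)$ edges of $Q$. In particular, $|Q|=jk+O(\theta k)$.
\end{lemma}

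\begin{proof}
By Lemma~\ref{lem:tour}, all distances between tips are $2k+O(\theta k)$. Hence, for $l\ge3$, the median $c_l$ of $z_1,z_2,z_l$ is at distance $k+O(\theta k)$ from each of these three tips. The medians lie on the path from $z_1$ to $z_2$, so they are within $O(\theta k)$ of $c=c_3$. The paths from $c$ to $z_i$ and $z_l$ share $\frac12(d(c,z_i)+d(c,z_l)-d(z_i,z_l))=O(\theta k)$ edges. Their union over all tips therefore has $jk+O(\theta k)$ edges.
\end{proof}

\section{Rigidity, stability, and rounding}\label{sec:rigidity}
\subsection{The equality cases}

We begin with the situation in which no scale below one is extremal. Cases~1 and~2 below start from dual forms of the calculations in~\cite[Propositions~3.7 and~3.11]{WL}.

\begin{lemma}\label{lem:key}
Let $\sigma$ be a finite measure on a metric tree. Put $f=M_\sigma$ and $G(a)=\int_a^1(f(s)-2s)\,ds$. Suppose that $G(0)\le0$ and that $G(a)<0$ for $0<a<1$. Then every subtree $P$ with $|P|\ge2$ satisfies $\sigma(P)\le|P|$, with equality only if $P$ is a unit star.
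\end{lemma}

\begin{proof}
Two arms of a unit star are covered by $(s,1-s)$ for every $s\in(0,1)$, so their union has measure at most $2\int_0^1f\le2$. Summing over cyclically consecutive pairs gives $\sigma(P)\le|P|$ for unit stars. It remains to show that $P$ is a unit star whenever $\sigma(P)\ge L:=|P|\ge2$. We use induction on the number of leaves, and then on $\lfloor L\rfloor$.

Choose a point $v$ such that every component of $P\setminus\{v\}$ has length at most $L/2$. Take the closures of these components, and merge two parts whenever their total length is at most $L/2$. We end with two or three parts, each of length at most $L/2$. One of the following cases applies.

\case{Case 1. Some part has length greater than $L-2$.}
Then $L<4$, so this part and the union of the others both have length less than $2$. Lemma~\ref{lem:NT} gives $0\le B\le A<1$ with $3A+B=L$. For $0<s<1$, monotonicity and $G(s)<0$ give $f(s)<1+s<L$. Thus no ball of radius less than one covers $P$, and $C:=A+B-1\ge0$.

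For $0\le t\le1$, the pair $(B-t(1-A),A+t(1-A))$ covers $P$, and its first entry is at most $A-t(1-B)$. Averaging over $t$ gives
\[
 \sigma(P)\le\frac1{1-B}\int_C^Af+\frac1{1-A}\int_A^1f
 =L+\frac{G(C)}{1-B}+G(A)\left(\frac1{1-A}-\frac1{1-B}\right).
\]
Hence $C=0$ and $A=B$, so $L=2$. Since $P$ has radius at least one, it is an interval of length two.

\case{Case 2. There are three nontrivial parts $P_1,P_2,P_3$ whose pairwise unions have length at least $2$.}
Each pairwise union has fewer leaves than $P$. By induction,
\[
 2L\le2\sigma(P)\le\sum_{i<l}\sigma(P_i\cup P_l)\le2L,
\]
and all three unions are unit stars. Suppose that $v$ is not the center of $P_1\cup P_2$. Then one part, say $P_1$, is an interval of length $x<1$, and $P_2$ has a point at distance $2-x$ from $v$. Since $P_1\cup P_3$ is a unit star, $P_3$ has such a point as well. Then $P_2\cup P_3$ has diameter greater than $2$, a contradiction. So $v$ is the center of all three unions, and $P$ is a unit star.

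\case{Case 3. There are two parts $P_1,P_2$, each of length $L/2\ge2$.}
If $v$ is not a leaf of both, we split one of them at $v$ and use Case~2. Otherwise, by induction, both are unit stars, so $L/2$ is an integer. If $L/2\ge3$, move the cut point slightly into $P_2$. Induction shows that the two new parts are again unit stars, although their lengths are not integers. If $L/2=2$, then $P$ is an interval of length four. For $0<s<1$, its initial segment of length $2s$ has measure at least $2s$, by induction applied to the complementary interval. Then $f(s)\ge2s$ on $(0,1)$, contrary to $G(1/2)<0$.
\end{proof}

The inequality in the next theorem is the dual form of Theorem~\ref{thm:WL}. Our argument reproves it and identifies the equality cases.

\begin{theorem}\label{thm:dual}
Let $Q$ be a metric tree of length $L\ge2r>0$, and let $\sigma\ne0$ be a finite measure on $Q$. Then
\begin{equation}\label{eq:dual}
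 \sigma(Q)\le\frac L{r^2}\int_0^rM_\sigma(s)\,ds.
\end{equation}
If equality holds, then $Q$ is an interval or a star with all arms of length $r$.
\end{theorem}

\begin{proof}
Normalize so that $r=1$ and $\sigma(Q)=L$. Put $f=M_\sigma$ and $\varphi(a)=a^{-2}\int_0^af$ for $0<a\le1$. Each edge of length $x$ is covered by at most $x/(2s)+1$ balls of radius $s$. Hence $\liminf_{a\to0}\varphi(a)\ge1$.

Suppose that $\varphi$ has a minimum $\mu\le1$ and a least minimizer $a_0$. Divide all lengths by $a_0$ and divide $\sigma$ by $\mu a_0$. The hypotheses of Lemma~\ref{lem:key} then hold, and the tree has length $L/a_0$ and measure $L/(\mu a_0)$. Thus $\mu=1$, and $Q$ is a star with arms of length $a_0$.

If $\inf\varphi<1$, then a least minimizer exists, which we have just excluded. So $\varphi\ge1$, and \eqref{eq:dual} follows.

Now let $\varphi(1)=1$. If a least minimizer $a_0$ exists, then $Q$ is a star with arms of length $a_0$. Moreover $a_0=1$, since otherwise
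\[
 L=f(a_0)\le\frac1{1-a_0}\int_{a_0}^1f=1+a_0<2.
\]
If there is no least minimizer, choose $a$ with $\varphi(a)=1$ such that every edge is longer than $3a$. By \eqref{eq:dual} at scale $a$, every subtree $P$ with $|P|\ge2a$ has $\sigma(P)\le|P|$. Let $s<a$. Applying this to the complement of an end segment of length $2s$ gives $f(s)\ge2s$. As $\varphi(a)=1$, we get $f(s)=2s$ for almost all $s<a$. If $v$ were a branch point, the same bound applied to the closures of the components of $Q\setminus B(v,s)$ would give $\sigma(B(v,s))\ge3s$. Hence $Q$ is an interval.
\end{proof}

If $\sigma_n\to\sigma$ weakly on a metric tree, then
\begin{equation}\label{eq:lsc}
 \int_0^rM_\sigma\le\liminf_n\int_0^rM_{\sigma_n}.
\end{equation}
Indeed, the portmanteau theorem for open balls gives $M_\sigma(s)\le\liminf_nM_{\sigma_n}(s+\zeta)$ for every $\zeta>0$. We integrate over $[0,r-\zeta]$, use Fatou's lemma, and let $\zeta\to0$. In particular, the minimum
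\[
 I_r(T)=\min\left\{\int_0^rM_\sigma:\sigma\text{ is a probability measure on }T\right\}
\]
is attained.

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
By Theorem~\ref{thm:duality}, the bound $E_\nu\le\alpha U[0,r]$ is achievable exactly when $\alpha\ge r/I_r(T)$. Theorem~\ref{thm:dual} gives $I_r(T)\ge r^2/L$, strictly so outside the two families. On an interval, normalized length measure attains $r^2/L$. On a star with arms of length $r$, the uniform measure on the leaves does so.
\end{proof}

\subsection{Stability and the reduction to two families}

\begin{lemma}\label{lem:stability}
For every $K$ and $\eps>0$ there is $\delta>0$ with the following property. Let $Q$ be a metric tree with $K\le|Q|\le4K$, and let $\sigma$ satisfy $\int_0^1M_\sigma\le1$ and $\sigma(Q)\ge|Q|-\delta$. Then either $\diam Q\ge|Q|-\eps$, or there is an integer $j$ with $\bigl||Q|-j\bigr|\le\eps$ such that $Q$ has $j$ points at pairwise distances at least $2-\eps$.
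\end{lemma}

\begin{proof}
Suppose that $(Q_n,\sigma_n)$ are counterexamples for positive $\delta_n\to0$, and put $t_n=\sqrt{\delta_n}$. As $M_{\sigma_n}(1/2)\le2<\sigma_n(Q_n)$, the diameter of $Q_n$ exceeds one. Let $Q_n'$ be the subtree formed by the midpoints of arcs of length $2t_n$. Every point of $Q_n$ is within $t_n$ of $Q_n'$. The nearest-point retraction therefore sends $\sigma_n$ to a measure $\sigma_n'$ with $M_{\sigma_n'}(s)\le M_{\sigma_n}(s+t_n)$.

Apply \eqref{eq:dual} with $r=1-t_n$ to a subtree of length $\max\{|Q_n'|,2\}$ containing $Q_n'$. For large $n$ it gives
\[
 |Q_n'|\ge(1-t_n)^2(|Q_n|-\delta_n)\ge|Q_n|-(8K+1)t_n.
\]
The leaves of $Q_n'$ start disjoint arcs of length $t_n$ outside $Q_n'$. Hence $Q_n'$ has at most $8K+1$ leaves.

Pass to a subsequence in which the $Q_n'$ have a common combinatorial model and all edge lengths converge. Let $Q$ be the limit tree, with edges of length zero contracted, so that $|Q|=\lim|Q_n|$. The edgewise affine maps $Q_n'\to Q$ change distances by $o(1)$, uniformly. The images of the $\sigma_n'$ have bounded mass by \eqref{eq:dual}; let $\sigma$ be a weak subsequential limit. Then $\sigma(Q)\ge|Q|$. By \eqref{eq:lsc}, $\int_0^{1-\zeta}M_\sigma\le1$ for every $\zeta>0$. Theorem~\ref{thm:dual} shows that $Q$ is an interval or a unit star. The conclusion therefore holds for some $Q_n$, a contradiction.
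\end{proof}

We now round. A basic solution of the linear program below is integral on all but boundedly many pieces.

\begin{proposition}\label{prop:trichotomy}
Let $\eps>0$ be small in terms of $K$. Let a tree $T$ with $k^2$ vertices be decomposed into pieces $Q_1,\ldots,Q_N$ with $Kk\le|Q_i|\le3Kk$. For large $k$, one of the following holds.
\begin{enumerate}
\item $T$ is $k$-burnable.
\item All but at most $\eps k$ pieces satisfy $\diam Q_i\ge|Q_i|-\eps k$.
\item All but at most $\eps k$ pieces are $\eps$-clusters.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\delta\le\eps$ from Lemma~\ref{lem:stability} for $\eps/4$, and fix an integer $J\ge8/(\eps\delta)$. Put $h=\lfloor k/J\rfloor$ and $r=(J-1)h$, so that $(1-2/J)k\le r\le k$. We ask for a probability distribution, for each $i$, on the covers of $Q_i$ by balls with radii in $\{h,2h,\ldots,(J-1)h\}$, such that each radius is used at most $h$ times in total in expectation.

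Suppose that this system is feasible. It has $N+J-1$ constraints apart from nonnegativity. So a basic solution assigns a single cover to all but at most $J-1$ pieces. In these covers, replace the balls of radius $mh$ by balls with distinct radii in $[mh,(m+1)h)$. By Lemma~\ref{lem:limb}, the other pieces can be covered by $O(J^2)$ balls of radius $\lceil h/2\rceil$. For these we use distinct radii in $[h/2,h)$. This gives (i).

Suppose that the system is infeasible. By separation, there are costs $p_1,\ldots,p_{J-1}\ge0$ for the radii, with average one, such that the least costs of covering the pieces sum to more than $(J-1)h=r$. Lemma~\ref{lem:balanced} gives measures $\sigma_i$ on $V(Q_i)$ with $\sum_i\sigma_i(Q_i)>r$, such that every ball of radius $mh$ centered at a vertex has measure at most $p_m$. The same bound holds for centers inside edges, since moving the center to a nearest vertex loses no vertex of the ball.

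Divide all lengths by $r$, and let $L_i\in[K,4K]$ be the new length of $Q_i$. Put $f(s)=p_{\lceil(J-1)s\rceil}$. Then $\int_0^1f=1$ and $M_{\sigma_i}\le f$ on $(0,1]$. By \eqref{eq:dual}, each $L_i-\sigma_i(Q_i)$ is nonnegative. Their sum is less than $k^2/r-r\le8k/J$. So Lemma~\ref{lem:stability} applies to all but at most $\eps k$ pieces. In the original scale, its first outcome gives $\diam Q_i\ge|Q_i|-\eps k$. Its second gives an $\eps$-cluster, after the points are moved to nearest vertices.

It remains to show that the two outcomes do not both occur. A piece with the first outcome is covered by at most $L_i/(2s-2\eps)+1$ balls of radius $s$. Since $L_i\ge1000$, this gives $f(s)\ge0.99\cdot2s$ on $[1/2,1]$. By Lemma~\ref{lem:cluster}, a piece with the second outcome is covered by one ball of radius $0.9$ and $j$ balls of radius $0.1$. Here $M_{\sigma_i}(0.9)\le10$ and $\sigma_i(Q_i)\ge j-1\ge998$, so $f(s)\ge0.98$ on $[0.1,1]$. Together these bounds would give $\int_0^1f\ge0.4\cdot0.98+0.75\cdot0.99>1$.
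\end{proof}

\section{Exact covers and the proof of the main theorem}\label{sec:exact}
\subsection{Path-like trees}

The \emph{capacity} of a set of radii is the sum of $2r+1$ over its members. A vertex of a tree $X$ is \emph{outer} if it is not the midpoint of a path of length $2k$. Let $\tau(X)$ count the outer vertices, and put $w(X)=\tau(X)-2k$. An outer vertex stays outer in every subtree containing it. Hence
\begin{equation}\label{eq:tau-drop}
 \tau(X)\le\tau(X')+|X|-|X'|\qquad\text{for every subtree }X'\text{ of }X.
\end{equation}

Let $\ell(X)$ be the number of vertices of degree at most one. The outer vertices are those removed by $k$ rounds of deleting all such vertices. So $\tau(X)\le k\ell(X)$, and the other vertices form a subtree, the \emph{core}, which may be empty.

If the core is nonempty, extend it at each of its leaves by a path of $k$ outer vertices, using two such paths if it is a single vertex. We call the resulting subtree $P$ a \emph{skeleton}. It satisfies
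\[
 w(X)=k(\ell(P)-2)+|X|-|P|\ge0.
\]
By \eqref{eq:tau-drop}, every subtree $X'$ of $X$ satisfies
\begin{equation}\label{eq:tau-sub}
 \tau(X')\le k\ell(X'\cap P)+|V(X')\setminus V(P)|\le\tau(X).
\end{equation}

The first lemma bounds the loss when the radii are imposed on us.

\begin{lemma}\label{lem:any-radii}
If $X$ has a nonempty core, then any set of radii less than $k$ with capacity at least $v(X)+2w(X)$ covers $X$.
\end{lemma}

\begin{proof}
Partition the vertices of a skeleton $P$ into $\ell(P)-1$ paths. Walk along each path, making a depth-first detour through everything outside $P$ that hangs from it. These walks have $v(X)+|X|-|P|$ terms in total. A ball of radius $r$ covers any $2r+1$ consecutive terms. We cover the walks in turn and waste less than $2k$ at the end of each walk before the last. A capacity of $v(X)+|X|-|P|+2k(\ell(P)-2)$ therefore suffices.
\end{proof}

Put $\ex(Y)=|Y|-\diam Y$. This quantity does not decrease when $Y$ is enlarged. The second lemma turns it into a gain.

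\begin{lemma}\label{lem:gain}
Every tree $Y$ with $|Y|\le24k$ has a decomposition into at most $100$ subtrees, each of diameter at most $k$, whose diameters sum to at most $|Y|-\lfloor\ex(Y)/1000\rfloor$.
\end{lemma}

\begin{proof}
Put $t=\lfloor\ex(Y)/1000\rfloor$, and let $D$ be a longest path. Partition its vertices into at most $241$ subpaths of length at most $k/10$. At least $t$ vertices outside $D$ hang from one of them, say $I$. Form a subtree $Z$ from $I$ and $t$ of these vertices, and extend $I$ along $D$ in each direction by $t$ edges or up to the end of $D$. Then $Z\cap D$ is a longest path of $Z$. So $\ex(Z)=t$ and $|Z|<k/5$.

Root $Y$ in $Z$ and put $\Lambda=\lfloor k/4\rfloor$. Cut $Y$ at every vertex whose depth is a positive multiple of $\Lambda$ and which has a descendant at distance $\Lambda$, separating the edges below it from the edge above. Every part has height less than $2\Lambda$. Every part other than the top one has at least $\Lambda$ edges, so there are at most $100$ parts. The top part contains $Z$, so its diameter is at most its length minus $t$.
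\end{proof}

The third lemma selects the region to be covered last.

\begin{lemma}\label{lem:last}
For every integer $s\ge1$ there is $0<\delta<1$ such that the following holds for large $k$. If $v(T)=k^2$ and $\tau(T)\le k^2/2$, then $T$ has a subtree $T_0$ with $|T_0|\ge\delta k^2$ such that $w(X)\le2w(T)/s$ for every subtree $X$ obtained by attaching fewer than $12k$ edges at each vertex of $T_0$.
\end{lemma}

\begin{proof}
Let $P$ be a skeleton of $T$. Suppose first that $w(T)\ge100s^2k$. Lemma~\ref{lem:limb} with $\Lambda=\lfloor k^2/(4s)\rfloor$ decomposes $T$ into between $s$ and $5s$ parts. Each part shares at most $5s$ vertices with other parts. A leaf of its intersection with $P$ is a shared vertex or a leaf of $P$. By \eqref{eq:tau-sub} and averaging, some part $T_0$ has $\tau(T_0)\le\tau(T)/s+5sk$. Edges can be attached only at shared vertices. So \eqref{eq:tau-drop} gives $w(X)\le w(T)/s+65sk\le2w(T)/s$.

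Suppose now that $w(T)<100s^2k$. Then $\ell(P)\le100s^2+2$ and $|P|\ge k^2/2$. For small $\delta=\delta(s)$, we can therefore find $s$ disjoint paths in $P$, each of length at least $2\delta k^2$, whose vertices all have degree two in $P$. At most $w(T)/s$ vertices outside $P$ hang from one of them, say $I$. Delete $12k$ vertices from each end of $I$, and let $T_0$ be the remaining path together with everything outside $P$ that hangs from it. Then $X$ lies in $I$ and the parts hanging from $I$. So \eqref{eq:tau-sub} gives $\tau(X)\le2k+w(T)/s$.
\end{proof}

\begin{proposition}\label{prop:path}
There is an absolute constant $\eps_0>0$ such that, for large $k$, every tree $T$ with $v(T)=k^2$ and $\tau(T)\le\eps_0k^2$ is $k$-burnable.
\end{proposition}

\begin{proof}
Put $\gamma=10^{-6}$, and take $\delta$ and $T_0$ from Lemma~\ref{lem:last} with $s=10^7$. Let $\eps_0$ be small in terms of $\delta$. Call a radius \emph{reserved} if it is a multiple of $\lceil10/\delta\rceil$.

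We maintain a subtree $X\supseteq T_0$ such that the radii used so far cover all vertices outside $X$. Initially $X=T$. By \eqref{eq:tau-sub}, $\tau(X)\le\eps_0k^2<v(X)$, so $X$ has a nonempty core. Let $\Gamma$ be the capacity of the unused radii minus $v(X)$; initially $\Gamma=0$. Each step will shrink $X$ and preserve
\begin{equation}\label{eq:surplus}
 \Gamma\ge\gamma\bigl(w(T)-w(X)\bigr)\ge0.
\end{equation}
We stop when $\Gamma\ge2w(X)$, because Lemma~\ref{lem:any-radii} then finishes the cover. It suffices to show that a step is available whenever $\Gamma<2w(X)$.

Some steps will \emph{pay for} a subtree $Y'$ with $|Y'|\le24k$ and $\ex(Y')\ge\delta k/10$, as follows. Decompose $Y'$ by Lemma~\ref{lem:gain}. Cover each part, of diameter $d$, using an unused reserved radius in $[d/2,d/2+10^{-8}\delta k]$. The capacity spent is at most $|Y'|-\ex(Y')/2000$. Such a step will remove at least $|Y'|$ vertices, so it raises $\Gamma$ by at least $\ex(Y')/2000\ge\delta k/20000$. No other step uses reserved radii or lowers $\Gamma$. Since $\Gamma<2\eps_0k^2$, at most $4\cdot10^6\eps_0k/\delta$ reserved radii have been used. For small $\eps_0$, the required radii are therefore available.

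If fewer than $12k$ edges of $X$ were attached at each vertex of $T_0$, then Lemma~\ref{lem:last} and \eqref{eq:surplus} would give $\Gamma\ge2w(X)$. So Lemma~\ref{lem:limb} yields a subtree $Y$ with $12k\le|Y|\le24k$ that shares no edge with $T_0$ and meets the rest of $X$ in one vertex $o$.

If $\ex(Y)\ge k/10$, we pay for $Y$ and delete $V(Y)\setminus\{o\}$. By \eqref{eq:tau-drop}, $w$ drops by at most $24k\le240\ex(Y)$. Thus \eqref{eq:surplus} persists.

Assume that $\ex(Y)<k/10$. A longest path $v_0v_1\cdots$ of $Y$ has length greater than $11k$. Orient it so that its vertex nearest to $o$ has index greater than $5k$. For $p\le5k$, let $h_p$ be the height of the part hanging from $v_p$. Then $h_p\le p$ and $\sum_ph_p<k/10$. For $i<4k$, let $X_i$ be the component of $X-v_iv_{i+1}$ containing $v_0$, and put $m_i=v(X_i)-i-1$. Call $i$ \emph{clean} if no $p\le5k$ satisfies $p-h_p\le i<p+h_p$.

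Let $i$ be clean. Then $p+h_p\le i$ for $p\le i$, so $\diam X_i=i$ and $\ex(X_i)=m_i$. Also $h_p\le p-i-1$ for $i<p\le5k$, so $v_{i+1},\ldots,v_{i+k}$ are outer in $X-X_i$. Of these, $\min\{k,i+1\}$ were not outer in $X$. The tree $X_i$ contains at most $m_i+\min\{k,i+1\}$ outer vertices of $X$. Therefore
\begin{equation}\label{eq:clean}
 w(X)-w(X-X_i)\le m_i.
\end{equation}

If $m_{3k}\ge\delta k/10$, choose a clean $i\in[3k,4k)$; fewer than $k/5$ indices are not clean. We pay for $X_i$ and delete it. By \eqref{eq:clean}, this preserves \eqref{eq:surplus}.

If $m_{3k}<\delta k/10$, then fewer than $\delta k/5$ indices $i\le2k$ are not clean. Since $\Gamma\ge0$ and $v(X)>\delta k^2$, at least $\delta k/2$ radii are unused. At most $\delta k/10+1$ of them are reserved. So some unused, unreserved $r$ makes $2r$ clean. We cover $X_{2r}$ by one ball of radius $r$ and delete it. This raises $\Gamma$ by $m_{2r}$, and \eqref{eq:clean} again preserves \eqref{eq:surplus}.
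\end{proof}

\subsection{Local covers of clusters}

\begin{definition}
A \emph{frame} of a tree $Q$ consists of a root $c$ and distinct vertices $o_1,\ldots,o_j$ of depth $\lfloor k/2\rfloor$, where $j\ge3$. The \emph{arm} $A_i$ is the subtree formed by $o_i$ and its descendants. We require all vertices to have depth at most $1.02k$, and all vertices outside the arms to have depth at most $0.52k$. Let $z_i$ be a deepest vertex of $A_i$, and put
\[
 h_i=|A_i|-d(o_i,z_i),\qquad g_i(t)=\max\{0,2t+1-2h_i\},\qquad\lambda(i,l)=d(z_i,z_l)+2h_l.
\]
Let $\lambda^-$ and $\lambda^+$ be the least and largest values of $\lambda(i,l)$ over $i\ne l$.
\end{definition}

For small $\theta$, Lemma~\ref{lem:cluster} gives every $\theta$-cluster with $j$ tips a frame with $j$ arms in which $d(c,z_i)=k+O(\theta k)$, $h_i=O(\theta k)$, and $\lambda^\pm=2k+O(\theta k)$.

In any frame, the edges counted by the $h_i$ lie outside the subtree spanned by the $z_i$. Summing $\lambda$ around a cyclic order from Lemma~\ref{lem:tour} therefore gives
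\begin{equation}\label{eq:tour}
 \lambda^++(j-1)\lambda^-\le2|Q|.
\end{equation}
A ball of negative radius is understood to be empty.

\begin{lemma}\label{lem:helly}
Let $Q$ be framed, and let $R\ge0.9k$ and $t_1,\ldots,t_j$ be integers. If $d(z_i,z_l)\le2R+g_i(t_i)+g_l(t_l)$ for all $i\ne l$, then balls of radii $R,t_1,\ldots,t_j$ cover $Q$.
\end{lemma}

\begin{proof}
The balls $B(z_i,R+g_i(t_i))$ and $B(c,\lfloor k/8\rfloor)$ intersect pairwise, so they have a common vertex $x$. This vertex lies outside the arms. The ball $B(x,R)$ contains every vertex outside the arms, and it contains $A_i$ if $g_i(t_i)=0$.

Otherwise, consider a vertex of $A_i\setminus B(x,R)$. Suppose that it lies at distance $h$ from the path between $o_i$ and $z_i$, and that its projection to this path is at distance $p$ from $z_i$. Then $h\le\min\{p,h_i\}$ and $p-h\le g_i(t_i)-1$. Hence $p+h\le2t_i$. All such vertices lie in the ball of radius $t_i$ centered on this path at distance $t_i$ from $z_i$. If the path is shorter than $t_i$, we use the center $o_i$.
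\end{proof}

The next lemma deals with the radii $0$ and $1$ in the tightest situation.

\begin{lemma}\label{lem:tight}
Let $Q$ be framed with $j$ arms, and let $|Q|\le jk-1$. Then one of the following holds.
\begin{enumerate}
\item Some $i\ne l$ satisfy $d(z_i,z_l)\le2(k-2)+g_l(0)$.
\item There are distinct $i,l,m$ and a vertex $x$ with $d(x,z_i)\le k-1$, $d(x,z_l)\le k-1+g_l(0)$, and $d(x,z_m)\le k-1+g_m(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (i) fails. Take the subtree $S$ spanned by the $z_i$, and prolong it by $h_i$ edges at each $z_i$. The new tree has $j$ leaves and length at most $jk-1$. Call its $i$th leaf \emph{bare} if $h_i=0$. Since (i) fails, any two leaves are at distance at least $2k-2$, with equality only if both are bare. By the definition of $g_i$, it is enough to find a vertex $x$ of $S$ whose distances to three leaves are at most
\[
 (k-1,k,k+1),\qquad\text{or at most }(k-1,k,k+2)\text{ with the third leaf bare.}
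\]

Choose a minimal set $Z$ of at least three leaves that spans a subtree $S'$ of length at most $|Z|k-1$. Suppose that $|Z|=3$, and let $a_1\le a_2\le a_3$ be the distances from the median to the leaves. Then $a_1\le k-1$, and $a_1+a_2\ge2k-2$ gives $a_3\le k+1$. If $a_2\le k$, we take the median. Otherwise the distances are $(k-3,k+1,k+1)$ and all three leaves are bare. One step toward the second leaf gives $(k-2,k,k+2)$.

Suppose that $|Z|\ge4$. Suppress the vertices of degree two in $S'$, keeping the lengths. By minimality, every edge at a leaf has length at most $k-1$. We are done if three leaves have a common neighbor, so assume that this does not happen. Two leaves with a common neighbor are both bare and at distance exactly $k-1$ from it. Root $S'$ at a leaf, and let $x$ be a branch vertex with the most ancestors. It has exactly two children, both leaves, and its parent $x'$ is a branch vertex.

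If $|Z|=4$, then $x'$ is adjacent to the other two leaves, and $d(x,x')\le3$. This gives distances at most $(k-1,k-1,k+2)$ from $x$ to bare leaves. If $|Z|\ge5$, deleting the two leaves at $x$ and using minimality gives $d(x,x')=1$. Another child of $x'$ is either a leaf or a branch vertex to which the same argument applies. In both cases a third leaf is within $k+1$ of $x$.
\end{proof}

\subsection{Star-like trees}

\begin{proposition}\label{prop:star}
Let $\eps>0$ be small in terms of $K$, and let $k$ be large. If outcome \textup{(iii)} of Proposition~\ref{prop:trichotomy} holds, then $T$ is $k$-burnable.
\end{proposition}

\begin{proof}
Fix $\eta>0$ small in terms of $K$, and assume that $\eps$ is small in terms of $\eta$. Note that $k/(4K)\le N\le k/K$. Call a piece \emph{good} if it is an $\eps$-cluster.

\case{Step 1. Counting balls.}
Put $\rho=\lfloor(1-\eta)k\rfloor$. For each piece $Q$, let $j=j(Q)$ be the common value in Lemma~\ref{lem:MM}. Lemma~\ref{lem:tour} gives $j\rho\le|Q|$, so $j\le4K$. For a good piece, it follows that $j$ is its number of tips, and then $|Q|=jk+O(\eps k)$. Define
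\[
 y=k-\sum_Qj(Q),\qquad\kappa=k+y,\qquad e(Q)=|Q|-j(Q)\kappa.
\]
Since the lengths of the pieces sum to $k^2-1$, we have $y=O(\eps k)$ and
\begin{equation}\label{eq:excess}
 \sum_Qe(Q)=k^2-1-(k-y)(k+y)=y^2-1.
\end{equation}

Call $Q$ \emph{regular} if $|Q|\le j(1+\eta)k$, and \emph{light} if $e(Q)<0$. Good pieces and light pieces are regular, and every piece has $e(Q)\ge-8K\eta k$. A regular piece is a $4K\eta$-cluster with $j\ge K/2$ tips. We frame it, using $\theta=\eps$ if it is good, and put
\[
 \omega^\pm=\lfloor\lambda^\pm/2\rfloor+1-\kappa.
\]
Then $\omega^\pm=O(\eta k)$ for regular pieces and $\omega^\pm=O(\eps k)$ for good pieces. By \eqref{eq:tour}, a light piece has $\omega^-\le0$.

\case{Step 2. Leaders and followers.}
The pieces that are not regular need $m_0=O(\eps k)$ balls of radius $\rho$ in total. We cover them using the radii $\rho,\ldots,\rho+m_0-1$. Let $N'$ be the number of regular pieces. The \emph{leaders} are the $N'$ largest remaining radii. Since $N'>\eta k+1$, the radii assigned so far are exactly the $N'+m_0$ largest ones. We call the radius $k-1-a$ \emph{leader $a$}. The $m_0$ numbers $a$ that are skipped all exceed $0.9\eta k$, and every leader is at least $0.9k$.

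Each regular piece will receive one leader and $j-1$ \emph{followers}. The number of followers is $F=k-y-m_0-N'$. For $0\le u<F$, \emph{follower $u$} is the radius $y+u$. All followers are smaller than the radii already assigned. If $y<0$, the first followers are empty balls. If $y>0$, the radii $0,\ldots,y-1$ are spare.

A list of $j-1$ integers is a \emph{demand list} for a piece with leader $a$ if the piece is covered by that leader and any $j-1$ followers whose numbers are at least the respective entries. The \emph{standard} list is
\begin{equation}\label{eq:demand}
 (a+\omega^-,\ a+\omega^+,\ \ldots,\ a+\omega^+).
\end{equation}
To check it, put $R=k-1-a$ and $t=y+a+\omega$, so that $2R+2t+1=2\kappa+2\omega-1$. If $\omega\ge\lfloor\lambda(i,l)/2\rfloor+1-\kappa$, then $d(z_i,z_l)\le2R+g_l(t)$. Choose $i,l$ with $\lambda(i,l)=\lambda^-$. Give no follower to arm $i$, the first one to arm $l$, and the others to the remaining arms. Lemma~\ref{lem:helly} now applies.

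All demands that we use are less than $2N$. The followers can be distributed so as to meet all demands provided that
\begin{equation}\label{eq:hall}
 \text{for each }0\le u<F,\text{ at least }u+1\text{ demands are at most }u.
\end{equation}

\case{Step 3. Reduction to an opening.}
Let $\Delta\ge1$ be an integer. A \emph{$\Delta$-opening} assigns leaders $0,\ldots,p-1$, where $p\le\eta k/2$, to $p$ regular pieces with demand lists such that followers $0,\ldots,p+\Delta-1$ can meet $p+\Delta$ distinct demands. We claim that $T$ is $k$-burnable if a $\Delta$-opening exists and at least $N/3$ pieces have $\omega^+\le\Delta$.

At least $N/4$ of these pieces lie outside the opening. Give them the next leaders in order, give the last leaders to the other regular pieces, and use the standard lists. Condition \eqref{eq:hall} is clear for $u<p+\Delta$ and for $u\ge2N$. In the remaining range, consider the $z=u-\Delta-p+1$ numbers in $[p,u-\Delta]$. At most half of them are skipped, because a skipped number forces $z\ge0.4\eta k\ge2m_0$. So at least $\min\{z/2,N/4\}$ pieces outside the opening have all their demands at most $u$. Each has at least eight demands. Including the opening, we count at least $p+\Delta+\min\{z,2N\}\ge u+1$ demands. This proves the claim.

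We will use one simple source of openings:
\begin{equation}\label{eq:opening}
 \text{if }\Delta\le p\le\eta k/2,\text{ then }p\text{ pieces with }\omega^-\le0\text{ and }\omega^+\le p\text{ form a }\Delta\text{-opening.}
\end{equation}
Indeed, followers $a$ and $p+a$ meet the first two demands of the piece with leader $a$.

\case{Step 4. Choosing $\Delta$.}
If at least $\eta k/10$ good pieces have $\omega^-\le0$, take $\Delta=p=\lfloor\eta k/10\rfloor$. Every good piece has $\omega^+\le\Delta$, so \eqref{eq:opening} and Step~3 finish the proof.

Assume otherwise. Then the number $q$ of light pieces is at most $\eta k/5$. Put
\[
 \Delta=\max\left\{1,\ \left\lfloor\frac q{4K+1}\right\rfloor,\ \left\lceil\frac{|y|}2\right\rceil\right\}.
\]
Thus $\Delta\le\eta k/5$ and $q+|y|\le9K\Delta$. By \eqref{eq:excess}, the positive values of $e$ sum to at most $y^2+8K\eta kq\le72K^2\eta k\Delta$. So at most $144K^2\eta k$ pieces have $e\ge\Delta/2$.

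Call a good piece \emph{plain} if $\omega^-\ge1$ and $e<\Delta/2$. At least $N/3$ pieces are plain. A plain piece has $\lambda^-\ge2\kappa$, so \eqref{eq:tour} gives
\begin{equation}\label{eq:plain}
 \lambda^+\le2\kappa+2e\le2\kappa+\Delta-1,\qquad\omega^+\le\Delta.
\end{equation}
By Step~3, it remains to find a $\Delta$-opening. By the definition of $\Delta$, one of the following four cases applies.

\case{Case 1. $q\ge(4K+1)\Delta$.}
Suppose that $\Delta$ light pieces have $\omega^-\le-\Delta$. Give them leaders $\Delta,\ldots,2\Delta-1$; followers $0,\ldots,\Delta-1$ meet their first demands. Give leaders $0,\ldots,\Delta-1$ to plain pieces. Followers $\Delta+a$ and $2\Delta+a$ meet two demands of the one with leader $a$. This is an opening with $p=2\Delta$.

Otherwise, $4K\Delta$ light pieces have $\lambda^-\ge2\kappa-2\Delta$. For them, \eqref{eq:tour} gives $\lambda^+\le2\kappa-2+2(j-1)\Delta$, so $\omega^+\le4K\Delta$. We apply \eqref{eq:opening} with $p=4K\Delta\le q$.

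\case{Case 2. $y\ge2\Delta-1$.}
Take $\Delta$ plain pieces and give each a different spare radius $t\in[\Delta-1,2\Delta-2]$. In such a piece, center the spare ball at the ancestor of $z_2$ at distance $t$. It covers this ancestor and all its descendants, and we delete them. The remaining tree is still framed, with a new deepest vertex $z_2$.

The length of $A_2$ drops by at least $t+1$, and its height drops by at most $t+1$. Since
\[
 \lambda(i,2)=d(z_i,o_2)+2|A_2|-d(o_2,z_2),
\]
each $\lambda(i,2)$ drops by at least $t+1\ge\Delta$. No value of $\lambda$ increases. By \eqref{eq:plain}, the reduced piece has $\omega^-\le0$ and $\omega^+\le\Delta$. We apply \eqref{eq:opening} with $p=\Delta$.

\case{Case 3. $y\le-(2\Delta-1)$.}
Give leaders $0,\ldots,\Delta-1$ to plain pieces. Each of these radii $R$ satisfies $2R\ge2(k-\Delta)\ge2\kappa+2\Delta-2\ge\lambda^+$. By Lemma~\ref{lem:helly}, the leader alone covers its piece. We may set all demands of these pieces to zero, which gives an opening with $p=\Delta$.

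\case{Case 4. $y=0$ and $\Delta=1$.}
By \eqref{eq:excess}, some piece is light, and we apply Lemma~\ref{lem:tight} to it. In outcome (i), give it leader $1$. By Lemma~\ref{lem:helly}, $(0,1+\omega^+,\ldots,1+\omega^+)$ is a demand list. Give leader $0$ to a plain piece; followers $1$ and $2$ meet two of its demands. This is an opening with $p=2$.

In outcome (ii), give the light piece leader $0$. By the triangle inequality and Lemma~\ref{lem:helly}, $(0,1,\omega^+,\ldots,\omega^+)$ is a demand list. This is an opening with $p=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\eps_0$ from Proposition~\ref{prop:path} and fix $K\ge\max\{1000,6/\eps_0\}$. Choose $\eps\le\eps_0/(8K)$ small enough for Propositions~\ref{prop:trichotomy} and~\ref{prop:star}. Let $k=\lceil\sqrt n\rceil$ be large.

Add leaves to a spanning tree of $G$ to obtain a tree $T$ with $k^2$ vertices. It suffices to show that $T$ is $k$-burnable, because moving each center to the nearest vertex of the spanning tree gives a cover of $G$. Decompose $T$ by Lemma~\ref{lem:limb} with $\Lambda=Kk$, and apply Proposition~\ref{prop:trichotomy}. Outcome (i) is the assertion, and outcome (iii) is settled by Proposition~\ref{prop:star}.

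In outcome (ii), \eqref{eq:tau-drop} gives $\tau(Q_i)\le2k+\eps k$ for all but at most $\eps k$ pieces. Hence
\[
 \tau(T)\le\sum_i\tau(Q_i)\le\frac{3k^2}K+4K\eps k^2\le\eps_0k^2,
\]
and Proposition~\ref{prop:path} completes the proof.
\end{proof}

\section{Consequences and sharp thresholds}\label{sec:consequences}

The main theorem replaces the error $o(\sqrt n)$ of Norin and Turcotte by a constant for graphs of every order.

\begin{corollary}\label{cor:additive}
There is an absolute constant $C$ such that every connected graph $G$ of order $n$ satisfies $b(G)\le\sqrt n+C$. Conjecture~\ref{conj:burning} has at most finitely many counterexamples.
\end{corollary}

\begin{proof}
Use Theorem~\ref{thm:main} for $n\ge n_0$ and the bound $b(G)\le n$ for $n<n_0$.
\end{proof}

For a metric tree $T$ of length $L>0$ and diameter $D$, let $\mathcal A(T)$ be the set of $r>0$ for which the conclusion of Theorem~\ref{thm:WL} holds. Wu and Lu~\cite[Section~5]{WL} showed that $\mathcal A(T)$ contains $(0,L-D/2]$, with equality for intervals and equal-arm stars. The equality cases above show that there are no other examples.

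\begin{corollary}\label{cor:range}
We have $\mathcal A(T)=(0,r^*]$, where $r^*$ is the larger root of $r^2=L\bigl(r-D/2+I_{D/2}(T)\bigr)$. Moreover, $r^*>L-D/2$ unless $T$ is an interval or an equal-arm star.
\end{corollary}

\begin{proof}
Put $\rho=D/2\le L/2$. Theorem~\ref{thm:WL} gives $(0,\rho]\subseteq\mathcal A(T)$. One ball of radius $\rho$ covers $T$, so $I_r(T)=I_\rho(T)+r-\rho$ for $r\ge\rho$. Put $\psi(r)=r^2-L(r-\rho+I_\rho(T))$. By Theorem~\ref{thm:duality}, a number $r\in[\rho,L]$ lies in $\mathcal A(T)$ exactly when $\psi(r)\le0$. For $r>L$ both conditions fail, since $L/r<1$ and $I_\rho(T)\le\rho$.

Finally, $\psi(\rho)=\psi(L-\rho)=\rho^2-LI_\rho(T)$. By Theorem~\ref{thm:dual}, this value is nonpositive, and it is negative unless $T$ is an interval or a star with all arms of length $\rho$.
\end{proof}

\end{document}
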